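\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbf{H}}
\newcommand{\aPO}{\mathbf{PO}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Subarithmetic subgroups of hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Gromov and Piatetski-Shapiro asked whether every lattice in $\PO(n,1)$ contains, or is even generated by, Zariski-dense subgroups of arithmetic lattices.
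We show that existence fails for the nonarithmetic Coxeter $5$-simplex and for infinitely many commensurability classes in dimension~$6$.
We also show that generation fails in every dimension $n\geq 4$, for entire commensurability classes.
The proofs compare a lattice with its Galois conjugates through equivariant $1$-Lipschitz maps.
They also yield the trace field of each closed geodesic in a gluing of arithmetic pieces.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

After constructing nonarithmetic hyperbolic manifolds out of arithmetic pieces, Gromov and Piatetski-Shapiro asked how much arithmetic an arbitrary lattice has to contain.
They call a discrete subgroup of $\PO(n,1)$ \emph{subarithmetic} if it is Zariski-dense and has a finite-index subgroup lying in an arithmetic lattice.
Their questions \cite[0.4]{GPS} are the following.
Does every lattice $\Gamma\subset\PO(n,1)$, perhaps for large $n$, contain a subarithmetic subgroup?
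Is $\Gamma$ generated by such subgroups?
If so, can $\Gamma\bs\Hy^n$ be partitioned into subarithmetic pieces?

Earlier work has focused on decompositions and on algebraic invariants.
Emery and Mila \cite{EM} proved that all gluings are \emph{pseudo-arithmetic}, and Kolpakov \cite{Kolpakov} recently found lattices in dimension~$4$ that are not.
Fisher, Lafont, Miller and Stover \cite{FLMS} and Mila \cite[Th.~1.3]{Mila} proved that the nonarithmetic Coxeter simplex group $\Delta_5$ of \cite{Vinberg67} is not commensurable to a gluing of arithmetic pieces.
The group $\Delta_5$ is pseudo-arithmetic, so its trace field and ambient group do not prevent it from having subarithmetic subgroups.
Such a subgroup need not come from a piece either: it could be a Schottky group.

In this article we answer the first question negatively in dimensions $5$ and~$6$, and the second one negatively in all dimensions $n\geq4$.
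Consider the following Coxeter diagrams:
\[
\begin{tikzpicture}[scale=0.95]
\foreach \i in {0,...,5}{
  \draw ({-60+60*\i}:1)--({60*\i}:1);
  \fill ({60*\i}:1) circle (2.2pt);}
\node at (0,-0.6) {$4$};
\begin{scope}[xshift=4.5cm]
\foreach \i in {0,...,6}{
  \draw ({90+360/7*\i}:1)--({90+360/7*\i+360/7}:1);
  \fill ({90+360/7*\i}:1) circle (2.2pt);}
\node at (0,-0.62) {$4$};
\end{scope}
\end{tikzpicture}
\]
The first defines $\Delta_5$.
The second defines a simplex in $\Hy^6$ with three vertices beyond infinity.
Truncating them gives a Coxeter polytope of finite volume, whose reflection group we denote by $\Delta_6$.

\begin{theorem}\label{th:intro-none}
The lattices $\Delta_5\subset\PO(5,1)$ and $\Delta_6\subset\PO(6,1)$ contain no subarithmetic subgroup.
Moreover, for each odd prime $a$ there is a lattice in $\PO(6,1)$ with trace field $\Q(\sqrt2,\sqrt a)$ containing no subarithmetic subgroup.
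In particular, such lattices form infinitely many commensurability classes.
\end{theorem}

Thus no finite cover of these orbifolds contains even one piece with subarithmetic fundamental group, whatever the shape of its boundary.
This strengthens the results of \cite{FLMS,Mila} on $\Delta_5$.
For the second question we prove:

\begin{theorem}\label{th:intro-generation}
For each $n\geq4$ there are infinitely many commensurability classes of cocompact lattices in $\PO(n,1)$, and infinitely many of non-cocompact ones, with the following property.
Every lattice in the class admits a homomorphism onto $\Z$ which vanishes on all of its subarithmetic subgroups.
In particular, no lattice in the class is generated by subarithmetic subgroups.
\end{theorem}

The same examples answer a related question of Emery and Mila (Corollary~\ref{cor:EM}).
They are cyclic gluings of the kind used by Raimbault \cite{Raimbault}, and the point is to locate all their subarithmetic subgroups.
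We do this for an arbitrary gluing $\Gamma\bs\Hy^n$ of arithmetic pieces with trace field $k$.
Each hyperplane lift $H$ of a gluing hypersurface has a \emph{twisting class} $a_H\in k^\times/(k^\times)^2$.
The hyperplanes with $a_H\neq1$ cut $\Hy^n$ into \emph{blocks} (see Section~\ref{sec:gluings}).

\begin{theorem}\label{th:intro-gluings}
Let $\Gamma\bs\Hy^n$ be a gluing of arithmetic pieces with trace field $k$, where $n\geq4$.
\begin{enumerate}
\item For each loxodromic element $\gamma\in\Gamma$ we have
\[
k(\tr\Ad\gamma^m\mid m\geq1)=k(\sqrt{a_H}\mid\text{the axis of $\gamma$ crosses $H$}).
\]
\item Each subarithmetic subgroup of $\Gamma$ stabilizes a block.
\end{enumerate}
\end{theorem}

Part (1) refines Mila's computation of the trace field of $\Gamma$ \cite{Mila} down to the level of a single closed geodesic.

Our results do not settle the first question for $n\geq7$, and the lattices of Theorem~\ref{th:intro-none} are not cocompact.
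The groups produced by our main theorem (Theorem~\ref{th:main}) exist for all $n\geq5$, but we can only complete them to lattices for $n\leq6$.

All three theorems rest on one observation.
Suppose that $\Gamma$ is related to one of its Galois conjugates by an equivariant $1$-Lipschitz map.
Then this map is an isometry on the convex hull of any subarithmetic subgroup, so it is enough to determine where it can be an isometry.
For a gluing the map is a folding.
This is the geometric form of the fact, used in \cite{Mila}, that Galois conjugation changes a gluing isometry by at most a reflection; folded representations of surface groups are studied in \cite{GKW}.
For the Coxeter groups the map comes from a positivity property of roots, combined with an extension theorem of Gu\'eritaud and Kassel \cite{GK}.
In dimension $2$, contracting maps to Galois conjugates go back to the modular embeddings of Cohen and Wolfart \cite{CW}.
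The second diagram above has level $2$ in the sense of Maxwell \cite{Maxwell}, and truncating such simplices is a classical construction.

Here is the plan of the article.
Section~\ref{sec:background} introduces short maps and proves the observation above.
Section~\ref{sec:main} contains the main theorem, and Section~\ref{sec:lattices} deduces Theorem~\ref{th:intro-none}.
Theorem~\ref{th:intro-gluings} is proved in Section~\ref{sec:gluings}, and Theorem~\ref{th:intro-generation} in Section~\ref{sec:examples}.

\section{Galois conjugates and short maps}\label{sec:background}

Throughout, $n\geq4$.
A subgroup of $\PO(n,1)$ is called \emph{Zariski-dense} if its Zariski-closure contains the identity component.
Its \emph{trace field} is generated over $\Q$ by the traces of its elements in the adjoint representation.
This field is a commensurability invariant \cite{Vinberg71}.

Let $K\subset\R$ be a number field and $f$ a quadratic form over $K$ of signature $(n,1)$.
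We write $\Hy_f$ for the hyperbolic space of $f$-negative real lines, and $\aPO_f(K)$ for the group of $K$-similitudes of $f$ modulo scalars.
An embedding $\sigma\colon K\to\R$ is \emph{hyperbolic} if $f^\sigma$ also has signature $(n,1)$.
It then induces a homomorphism $\gamma\mapsto\gamma^\sigma$ from $\aPO_f(K)$ to the isometry group of $\Hy_{f^\sigma}$, and $\tr\Ad\gamma^\sigma=\sigma(\tr\Ad\gamma)$.

\begin{definition}
Let $\sigma$ be hyperbolic and let $\Gamma\subset\aPO_f(K)$ be a subgroup.
\begin{enumerate}
\item $\Gamma$ is \emph{$\sigma$-rational} if $\sigma$ fixes $\tr\Ad\gamma$ for all $\gamma$ in some finite-index subgroup of $\Gamma$.
\item A \emph{short map} for $(\Gamma,\sigma)$ is a $1$-Lipschitz map $F\colon\Hy_f\to\Hy_{f^\sigma}$ such that $F\circ\gamma=\gamma^\sigma\circ F$ for all $\gamma\in\Gamma$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:rational}
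Let $\Lambda\subset\aPO_f(K)$ be Zariski-dense and let $\sigma$ be hyperbolic.
\begin{enumerate}
\item If $\Lambda$ is subarithmetic, then it is $\sigma$-rational.
\item If $\Lambda$ is $\sigma$-rational, then there is an isometry $g\colon\Hy_f\to\Hy_{f^\sigma}$ such that $\gamma^\sigma=g\gamma g^{-1}$ for all $\gamma$ in a finite-index subgroup of $\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
We pass freely to finite-index subgroups.
The group $\Lambda^\sigma$ is again Zariski-dense, so it contains a loxodromic element and its adjoint traces are unbounded.

(1) We may assume that $\Lambda$ consists of $k$-points of an algebraic group over a totally real field $k\subset\R$, this group being compact at all non-trivial embeddings of $k$.
The trace field $k_0$ of $\Lambda$ then lies in $k\cap K$, and every non-trivial embedding of $k$ sends the adjoint traces of $\Lambda$ to a bounded set.
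If $\sigma$ were non-trivial on $k_0$, its restriction to $k_0$ would extend to such an embedding, a contradiction.

(2) Let $G$ and $G'$ be the identity components of the real algebraic groups $\aPO_f$ and $\aPO_{f^\sigma}$.
They are adjoint and absolutely simple.
We may assume that the Zariski-closure $Z$ of $\{(\gamma,\gamma^\sigma)\mid\gamma\in\Lambda\}$ lies in $G\times G'$ and satisfies the equation $\tr\Ad x=\tr\Ad y$.
Thus $Z$ is a proper subgroup projecting onto both factors.
By simplicity it is the graph of an isomorphism $G\to G'$ defined over $\R$.
Any such isomorphism is induced by an isometry of the symmetric spaces.
\end{proof}

For a non-elementary discrete group $\Lambda$, let $C(\Lambda)$ be the closed convex hull of the axes of its loxodromic elements.
Equivalently, it is the convex hull of the limit set.
It is $\Lambda$-invariant, and does not change when $\Lambda$ is replaced by a finite-index subgroup.
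If $\Lambda$ is Zariski-dense, it preserves no proper totally geodesic subspace, so $C(\Lambda)$ has non-empty interior.

\begin{lemma}\label{lem:hull}
Let $h\colon\Hy^n\to\Hy^n$ be $1$-Lipschitz.
Then the fixed set of $h$ is closed and convex.
If $h$ commutes with a non-elementary discrete group $\Lambda$, then it fixes $C(\Lambda)$ pointwise.
\end{lemma}
\begin{proof}
If $h$ fixes $x$ and $y$, and $z\in[x,y]$, then $d(hz,x)\leq d(z,x)$ and $d(hz,y)\leq d(z,y)$.
Hence $hz=z$, which gives the first claim.

Let $\gamma\in\Lambda$ be loxodromic with axis $A$.
For $x\in A$ we have $d(hx,\gamma hx)\leq d(x,\gamma x)$, so $hx\in A$.
Identify $A$ with $\R$.
The function $h(x)-x$ is non-increasing and periodic, hence constant.
So $h$ translates $A$ by some $t\geq0$ towards one of its endpoints $\xi$.

Choose a second axis $A'$ sharing no endpoint with $A$, and define $t'$ and $\xi'$ likewise.
As $x\to\xi$ along $A$ and $x'\to\xi'$ along $A'$, the difference $d(hx,hx')-d(x,x')$ tends to $t+t'$.
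Hence $t=0$.
Thus $h$ fixes all axes pointwise, and therefore $C(\Lambda)$.
\end{proof}

Applying this to $h=g^{-1}F$, with $g$ as in Lemma~\ref{lem:rational}, we obtain:

\begin{proposition}\label{prop:isometric}
Let $\Gamma\subset\aPO_f(K)$ be discrete and let $F$ be a short map for $(\Gamma,\sigma)$.
Let $\Lambda\subset\Gamma$ be Zariski-dense and $\sigma$-rational, for instance subarithmetic.
Then $F$ agrees with an isometry on $C(\Lambda)$.
\end{proposition}

To produce short maps we use the following special case of the equivariant Kirszbraun--Valentine theorem.

\begin{theorem}[Gu\'eritaud--Kassel {\cite[Th.~1.6]{GK}}]\label{th:GK}
Let $\Gamma\subset\PO(n,1)$ be geometrically finite, let $\rho\colon\Gamma\to\PO(n,1)$ be a homomorphism, and let $o\in\Hy^n$.
Then every $\rho$-equivariant $1$-Lipschitz map $\Gamma o\to\Hy^n$ extends to a $\rho$-equivariant $1$-Lipschitz map $\Hy^n\to\Hy^n$.
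\end{theorem}

\section{Main Theorem}\label{sec:main}

Let $n\geq5$, and let $\sigma$ be the non-trivial automorphism of $\Q(\sqrt2)$.
Consider the vector space over $\Q(\sqrt2)$ with basis $\alpha_0,\dots,\alpha_n$.
Define a symmetric bilinear form $B$ by
\[
B(\alpha_i,\alpha_i)=2,\qquad B(\alpha_i,\alpha_{i+1})=-1\quad(0\leq i<n),\qquad B(\alpha_n,\alpha_0)=-\sqrt2,
\]
all other pairs of basis vectors being orthogonal.
Put $f(x)=B(x,x)$.
The determinant of the Gram matrix is
\[
D=2-n-2\sqrt2,
\]
so that $D<\sigma(D)<0$.
The vectors $\alpha_1,\dots,\alpha_n$ span a positive definite subspace of type $A_n$, for both $f$ and $f^\sigma$.
Hence both forms have signature $(n,1)$.

Let $\omega_0,\dots,\omega_n$ be the dual basis, so that $B(\omega_i,\alpha_j)=\delta_{ij}$.
Multiplying by the Gram matrix, one checks that for $i\leq j$
\begin{equation}\label{eq:dual}
B(\omega_i,\omega_j)=\frac{m_{ij}}{D},\qquad m_{ij}=2-(i-1)(n-1-j)+(j-i)\sqrt2.
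\end{equation}
In particular $m_{00}=n+1$.
So $\omega_0$ defines a point $o\in\Hy_f$, and its conjugate defines a point $o'\in\Hy_{f^\sigma}$.
We represent points of $\Hy_f$ by vectors in the half of the light cone containing $\omega_0$.

Let $W=W_n$ be generated by the reflections $s_i(x)=x-B(x,\alpha_i)\alpha_i$.
It is the Coxeter group whose diagram is an $(n+1)$-cycle with one label $4$.
It acts discretely on $\Hy_f$ with fundamental chamber
\[
P=\{x\in\Hy_f\mid B(x,\alpha_i)\geq0\text{ for all }i\},
\]
see \cite{Vinberg85}.
In particular it is geometrically finite.
We write $W_{(j)}$ for the subgroup generated by the $s_i$ with $i\neq j$.
The vectors fixed by $W_{(j)}$ are the multiples of $\omega_j$.

\begin{theorem}\label{th:main}
For $n\geq5$, every Zariski-dense subgroup of $W_n$ has trace field $\Q(\sqrt2)$.
In particular, no such subgroup is $\sigma$-rational or subarithmetic.
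\end{theorem}

The proof needs two lemmas.
The first one constructs a short map, and the second one restricts the sets on which it can be an isometry.

\begin{lemma}\label{lem:short}
There is a short map for $(W,\sigma)$.
\end{lemma}
\begin{proof}
Let $R=\{p+q\sqrt2\mid p,q\in\Z_{\geq0}\}$.
This set is closed under sums and products, and $|\sigma(c)|\leq c$ for $c\in R$.
Write $|w|$ for the word length in $W$.

We claim that if $|ws_i|>|w|$, then the coordinates of $w\alpha_i$ lie in $R$.
We follow the usual proof of positivity of roots \cite[Th.~5.4]{Humphreys}, by induction on $|w|$.
If $w\neq1$, choose $j$ with $|ws_j|<|w|$.
Write $w=vu$, where $u\in\langle s_i,s_j\rangle$ and $v$ has minimal length in $w\langle s_i,s_j\rangle$.
Then $|v|<|w|$, and the induction hypothesis applies to $v\alpha_i$ and $v\alpha_j$.
Moreover $|us_i|>|u|$, so $u\alpha_i$ is a positive root of a system of type $A_1\times A_1$, $A_2$ or $B_2$.
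Thus it is a combination of $\alpha_i$ and $\alpha_j$ with coefficients in $\{0,1,\sqrt2\}$, and the claim follows.

Now if $|s_iw|>|w|$, we have
\[
\omega_0-s_iw\omega_0=(\omega_0-w\omega_0)+B(\omega_0,w^{-1}\alpha_i)\,\alpha_i,
\]
and the last coefficient lies in $R$ by the claim.
By induction, the number $c(w)=B(\omega_0,\omega_0-w\omega_0)$ lies in $R$ for every $w\in W$.
Both $W$ and $W^\sigma$ preserve the two halves of their light cones, so \eqref{eq:dual} gives
\[
\cosh d(o',w^\sigma o')=1+\frac{|\sigma(D)|}{n+1}\,\sigma(c(w))\leq1+\frac{|D|}{n+1}\,c(w)=\cosh d(o,wo).
\]
Hence $wo\mapsto w^\sigma o'$ is a well-defined equivariant $1$-Lipschitz map.
It extends to $\Hy_f$ by Theorem~\ref{th:GK}.
\end{proof}

\begin{lemma}\label{lem:mirrors}
Let $F$ be a short map for $(W,\sigma)$.
Assume that $F$ agrees with an isometry $g$ on a non-empty connected open set $U$.
Then there are $w\in W$ and an index $j$ such that $\overline U\subset wW_{(j)}P$.
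\end{lemma}
\begin{proof}
After translating $U$ and changing $g$ accordingly, we may assume that $U$ meets the interior of $P$.
Consider the subgroup
\[
W_g=\{w\in W\mid w^\sigma=gwg^{-1}\}.
\]
If $U$ meets the mirror of a reflection $r\in W$, then $r\in W_g$.
Indeed, for $x$ near a point of $U$ on this mirror, we have $g(rx)=F(rx)=r^\sigma F(x)=r^\sigma g(x)$.

On the other hand, some $s_j$ lies outside $W_g$.
Otherwise a linear isometry inducing $g$ would send each $\alpha_i$ to plus or minus its conjugate.
The product
\[
B(\alpha_0,\alpha_1)B(\alpha_1,\alpha_2)\cdots B(\alpha_n,\alpha_0)=\pm\sqrt2
\]
is insensitive to these signs, so it would be fixed by $\sigma$, which is absurd.

Any chamber whose interior meets $U$ can be reached from $P$ by a path in $U$ that crosses one mirror at a time.
Suppose the path goes from $vP$ to $vs_iP$, where $v\in W_g\cap W_{(j)}$.
Then $vs_iv^{-1}\in W_g$, hence $s_i\in W_g$, and so $i\neq j$.
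Thus $vs_i\in W_g\cap W_{(j)}$ as well.
By induction, a dense subset of $U$ lies in the closed set $W_{(j)}P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Suppose that $\Lambda\subset W$ is Zariski-dense and $\sigma$-rational.
Let $F$ be given by Lemma~\ref{lem:short}, and let $U$ be the interior of $C(\Lambda)$.
By Proposition~\ref{prop:isometric} and Lemma~\ref{lem:mirrors}, we have $U\subset wW_{(j)}P$ for some $w$ and $j$.
Since $\Lambda$ preserves $U$ and $W$ acts simply transitively on chambers, we get $\Lambda\subset wW_{(j)}w^{-1}$.
So $\Lambda$ fixes the vector $w\omega_j$, contradicting Zariski-density.

The trace field of a Zariski-dense subgroup of $W$ is therefore a subfield of $\Q(\sqrt2)$ other than $\Q$.
The last assertion follows from Lemma~\ref{lem:rational}.
\end{proof}

\section{Lattices in dimensions 5 and 6}\label{sec:lattices}

We have $W_5=\Delta_5$, so Theorem~\ref{th:main} already proves Theorem~\ref{th:intro-none} for this lattice.
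For the rest of the section let $n=6$.
Then $D=-4-2\sqrt2$, and \eqref{eq:dual} gives
\[
(m_{00},\dots,m_{66})=(7,2,-1,-2,-1,2,7).
\]
Moreover $m_{ij}>0$ whenever $i<j$, with $m_{23}=m_{34}=\sqrt2$ and $m_{24}=1+2\sqrt2$.
For $j=2,3,4$ we have $f(\omega_j)>0$.
Let $H_j$ be the hyperplane orthogonal to $\omega_j$, and let $r_j$ be the reflection in $H_j$.
Put
\[
Q=\{x\in P\mid B(x,\omega_j)\leq0\text{ for }j=2,3,4\}.
\]

\begin{lemma}
$Q$ is a Coxeter polytope of finite volume.
\end{lemma}
\begin{proof}
Near $o$ the sets $Q$ and $P$ coincide, so $Q$ has non-empty interior.
The inward normals $\alpha_i$ and $-\omega_j$ have pairwise non-positive products.
The values of $m_{ij}$ show that $H_2$, $H_3$ and $H_4$ are disjoint in $\Hy_f$.
Each $H_j$ is orthogonal to the mirrors of the $s_i$ with $i\neq j$.
It is disjoint from the mirror of $s_j$, because $f(\alpha_j)f(\omega_j)\leq4/|D|<1=B(\alpha_j,\omega_j)^2$.
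So $Q$ is a Coxeter polyhedron.

Let $x=\sum t_i\omega_i$ be non-zero, with all $t_i\geq0$ and with $B(x,\omega_j)\leq0$ for $j=2,3,4$.
For the other indices $j$ we have $B(x,\omega_j)<0$ automatically.
Hence $f(x)=\sum t_jB(x,\omega_j)\leq0$.
The polyhedral cone defining $Q$ therefore lies in one half of the closed light cone, and $Q$ has finite volume.
\end{proof}

The lattice $\Delta_6$ is generated by $W$ and $r_2,r_3,r_4$.
The $H_j$ are disjoint and meet the other facets of $Q$ only at right angles.
Consequently $\Omega=WQ$ is a convex set, bounded by the disjoint hyperplanes $wH_j$ with $w\in W$.
The stabilizer of $H_j$ in $W$ is $W_{(j)}$.
It acts on $H_j$ with the finite-volume fundamental domain $Q\cap H_j$.

We fix a short map $F$ for $(W,\sigma)$ and examine it on $\partial\Omega$.
For $j=2,3,4$, let $L_j$ be the $\Z$-span of the vectors $\alpha_i$ with $i<j$ and $\sqrt2\alpha_i$ with $i>j$.
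It spans $\omega_j^\perp$, it is preserved by $W_{(j)}$, and $B$ takes integer values on it.
Therefore the $\R$-linear extension $g_j$ of $\sigma|_{L_j}$ is an isometry from $H_j$ onto the mirror of $r_j^\sigma$.
It satisfies $g_jw=w^\sigma g_j$ for $w\in W_{(j)}$.

\begin{lemma}\label{lem:boundary}
The map $F$ has the following properties.
\begin{enumerate}
\item $F=g_j$ on $H_j$.
\item No isometry agrees with $F$ on non-empty open subsets of two distinct boundary hyperplanes of $\Omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Extend $g_j$ to an isometry $\Hy_f\to\Hy_{f^\sigma}$.
Then $g_j^{-1}F$ commutes with $W_{(j)}$, and $C(W_{(j)})=H_j$.
So Lemma~\ref{lem:hull} applies.

(2) Suppose that $g$ agrees with $F$ on non-empty open subsets of $H$ and $H'$, where $H\neq H'$.
By (1), $F$ is isometric on each of these hyperplanes, so $F=g$ on $H\cup H'$.
By Lemma~\ref{lem:hull}, $F=g$ on the convex hull of $H\cup H'$, which has non-empty interior.
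Lemma~\ref{lem:mirrors} then gives $H\cup H'\subset wW_{(j)}P$ for some $w$ and $j$.

The hyperplane $H$ meets the interior of a chamber, so its stabilizer in $W$ lies in $wW_{(j)}w^{-1}$ and fixes $w\omega_j$.
But this stabilizer is conjugate to some $W_{(i)}$, and it only fixes vectors normal to $H$.
Thus $H=(w\omega_j)^\perp$.
The same holds for $H'$, a contradiction.
\end{proof}

Next we build the infinite family.
We glue two quotients of $\Omega$ by a similitude with non-square multiplier, in the spirit of the twists of \cite[\S6]{Mila}.

\begin{example}\label{ex:twists}
Let $a$ be an odd prime and put $L=L_2$.
The vectors $\alpha_1,\alpha_0,\sqrt2\alpha_6,\sqrt2\alpha_5$ form a basis of a root system $F_4$ with short roots of norm~$2$.
Their rational span is therefore isometric to $\langle1,1,1,1\rangle$.
The determinant of $L$ is $2^4m_{22}=-16$, so that
\[
L\otimes\Q\cong\langle1,1,1,1\rangle\perp\langle1,-1\rangle.
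\]
Both summands admit similitudes with multiplier $a$; for the first one, multiply by a rational quaternion of norm $a$.
Let $A$ be such a similitude of $L\otimes\Q$.
Changing its sign if necessary, we may assume that it preserves the halves of the light cone.
Let $h$ act as $A/\sqrt a$ on $\omega_2^\perp$ and fix $\omega_2$.
It is an isometry of $f$ defined over $K=\Q(\sqrt2,\sqrt a)$.

The group $W_{(2)}$ is the Coxeter group $[3,4,3,3,3]$.
It has the smallest covolume among non-cocompact lattices in $\PO(5,1)$ \cite{Hild}.
Hence it is the whole group of isometries of $L$ that preserve the halves of the light cone.

For $m\geq3$ let $W(m)$ be the principal congruence subgroup of $W$ of level $m$, with respect to the $\Z[\sqrt2]$-span of the $\alpha_i$.
It is torsion-free.
The groups $W_{(2)}\cap W(m)$ define the same topology on $W_{(2)}$ as the congruence subgroups with respect to $L$.
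Since $A$ is rational, there is an open subgroup $\Lambda_1\subset W_{(2)}\cap W(3)$ such that $\Lambda_2=h^{-1}\Lambda_1h$ is also an open subgroup of $W_{(2)}\cap W(3)$.
Choose a multiple $m$ of $3$ with $W_{(2)}\cap W(m)\subset\Lambda_1\cap\Lambda_2$, and set $\Gamma_i=\Lambda_iW(m)$.
Then $\Gamma_i$ is a torsion-free subgroup of finite index in $W$, and $\Gamma_i\cap W_{(2)}=\Lambda_i$.

The manifolds $\Gamma_i\bs\Omega$ have finite volume and totally geodesic boundary of finite volume.
The map $h$ induces an isometry between their boundary components $\Lambda_2\bs H_2$ and $\Lambda_1\bs H_2$.
Glue them along this isometry and double the result along the remaining boundary.
We obtain a complete hyperbolic $6$-manifold $M_a$ of finite volume \cite[2.10.B]{GPS}.

By Theorem~\ref{th:main}, each $\Gamma_i$ has trace field $\Q(\sqrt2)$.
The non-trivial automorphism of $K/\Q(\sqrt2)$ sends $h$ to $-r_2h$, so the gluing isometry has field of definition $K$.
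By \cite[Th.~3.1]{Mila} this field is the trace field of the gluing, and by \cite[Prop.~5.5]{Mila} doubling does not change it.
So $M_a$ has trace field $K$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{th:intro-none}]
Let $\Gamma$ be $\Delta_6$ or the fundamental group of $M_a$.
In the second case, extend $\sigma$ to $K$ by letting it fix $\sqrt a$.

By construction, $\Hy_f$ is tiled by copies $\gamma\Omega$ of $\Omega$, indexed by a $\Gamma$-invariant set of cosets $\gamma W$.
Here $\gamma$ lies in the group generated by $W$, the $r_j$ and $h$, which also contains $\Gamma$.
Two adjacent tiles can be written as $\gamma\Omega$ and $\gamma r_jt\Omega$, with common wall $\gamma H_j$, where either $t=1$, or $j=2$ and $t=h^{\pm1}$.

Define $\widehat F=\gamma^\sigma F\gamma^{-1}$ on $\gamma\Omega$.
This depends only on the coset $\gamma W$.
Since $A$ is rational, we have $t^\sigma g_j=g_jt$ on $H_j$.
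By Lemma~\ref{lem:boundary}(1) it follows that
\[
(r_jt)^\sigma F(r_jt)^{-1}=r_j^\sigma t^\sigma g_jt^{-1}=g_j=F\quad\text{on }H_j.
\]
So the definitions agree on common walls, and $\widehat F$ is a short map for $(\Gamma,\sigma)$.

Suppose that $\Lambda\subset\Gamma$ is subarithmetic, and let $U$ be the interior of $C(\Lambda)$.
By Proposition~\ref{prop:isometric}, $\widehat F$ agrees with an isometry on $U$.
By Lemma~\ref{lem:boundary}(2), $U$ meets at most one wall of each tile.
Being connected, it meets at most one wall altogether.
If it meets one, then $\Lambda$ preserves this hyperplane and is not Zariski-dense.
If it meets none, then $\Lambda$ preserves a tile $\gamma\Omega$.
In that case $\gamma^{-1}\Lambda\gamma$ is a subarithmetic subgroup of $W$, contrary to Theorem~\ref{th:main}.

Finally, the $M_a$ are pairwise non-commensurable, because their trace fields are distinct.
\end{proof}

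\section{Gluings of arithmetic pieces}\label{sec:gluings}

Let $M=\Gamma\bs\Hy^n$ be a gluing of arithmetic pieces, with $n\geq4$.
As in \cite[Def.~2.1]{Mila}, this means that $M$ is obtained by cutting arithmetic manifolds along disjoint totally geodesic hypersurfaces of finite volume, and then identifying pairs of distinct boundary components by isometries.
The hyperplane lifts of the gluing hypersurfaces will be called \emph{walls}.
They are disjoint, and they cut $\Hy^n$ into \emph{tiles}, whose adjacency graph is a tree.
No element of $\Gamma$ exchanges the two sides of a wall.
The stabilizer $\Gamma_T$ of a tile $T$ is Zariski-dense \cite[1.7.B]{GPS}, hence subarithmetic.
Since $\Gamma_T\bs T$ and its boundary have finite volume, $C(\Gamma_T)=T$.

Write $\Hy^n=\Hy_f$ for a real quadratic form $f$ on $\R^{n+1}$.
By \cite[\S2]{EM}, all pieces have the same trace field $k$, and each tile $T$ carries a $k$-structure $V_T\subset\R^{n+1}$ with the following properties:
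\begin{itemize}
\item a positive multiple of $f$ takes values in $k$ on $V_T$;
\item $\Gamma_T$ preserves $V_T$ up to real scalars;
\item each wall of $T$ has a normal vector in $V_T$.
\end{itemize}
A Zariski-dense group preserves at most one $k$-structure up to scalars.
Indeed, its commutator subgroup preserves any such structure exactly, and spans the algebra of its $k$-endomorphisms by Burnside's Theorem.
The same argument applies to the stabilizer of a wall, acting on the linear span of this wall.

Fix a tile $T_0$, and scale $f$ so that it takes values in $k$ on $V_{T_0}$.
Moving along the tree, we can rescale the other $V_T$ in a unique way so that, for adjacent tiles $T$ and $T'$ with common wall $H$,
\[
V_T=L\oplus ke,\qquad V_{T'}=L\oplus ke'.
\]
Here $L$ spans $H$, and $e,e'$ are normal to $H$.
By induction, $f$ takes values in $k$ on every $V_T$.

\begin{definition}
The \emph{twisting class} $a_H$ of the wall $H$ is the class of $f(e')/f(e)$ in $k^\times/(k^\times)^2$.
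A \emph{block} is the closure of a connected component of the complement of the walls with $a_H\neq1$.
\end{definition}

The class $a_H$ depends only on the two $k$-structures up to scalars, so it is $\Gamma$-invariant.
Let $K\subset\R$ be generated over $k$ by all the $\sqrt{a_H}$.
This is a finite Galois extension of $k$, and the $K$-span $V_K$ of $V_T$ does not depend on $T$.
Each $\gamma\in\Gamma$ is induced by a linear map $\tilde\gamma$ sending $V_{T_0}$ to $V_{\gamma T_0}$.
By uniqueness of the rescaling, $\tilde\gamma$ sends $V_T$ to $V_{\gamma T}$ for every $T$.
In a basis of $V_{T_0}$ we thus have $\Gamma\subset\aPO_f(K)$, and $f^\sigma=f$ for $\sigma\in\Gal(K/k)$.
We call $H$ a \emph{$\sigma$-fold} if $\sigma(\sqrt{a_H})=-\sqrt{a_H}$.

\begin{lemma}\label{lem:folding}
For each $\sigma\in\Gal(K/k)$ there is a short map $F$ for $(\Gamma,\sigma)$ which agrees on each tile $T$ with an isometry $F_T$.
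If $T$ and $T'$ meet along a wall $H$, with reflection $r_H$, then $F_{T'}=F_Tr_H$ when $H$ is a $\sigma$-fold, and $F_{T'}=F_T$ otherwise.
\end{lemma}
\begin{proof}
Let $J_T$ be the $\sigma$-semilinear automorphism of $V_K$ fixing $V_T$ pointwise.
The map $F_T=J_{T_0}J_T^{-1}$ is $K$-linear.
In the notation above, $J_T$ and $J_{T'}$ agree on $L$.
Since $e'$ is a $k$-multiple of $\sqrt{a_H}\,e$, we have $J_{T'}e=-e$ if $H$ is a $\sigma$-fold, and $J_{T'}e=e$ otherwise.
As $J_T$ commutes with $r_H$, this gives the stated relation between $F_T$ and $F_{T'}$.

Since $F_{T_0}$ is the identity, all $F_T$ are isometries.
They agree on common walls and so define a $1$-Lipschitz map $F$.
Finally, $\tilde\gamma J_T=J_{\gamma T}\tilde\gamma$, and hence
\[
F_{\gamma T}\tilde\gamma=J_{T_0}\tilde\gamma J_T^{-1}=(J_{T_0}\tilde\gamma J_{T_0}^{-1})F_T=\tilde\gamma^\sigma F_T.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:intro-gluings}]
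(1) Both fields lie between $k$ and $K$.
So it is enough to show that $\sigma\in\Gal(K/k)$ fixes all the numbers $\tr\Ad\gamma^m$ exactly when the axis of $\gamma$ crosses no $\sigma$-fold.

Assume first that it crosses none.
If the axis lies in a wall, let $T$ be an adjacent tile, so that $\gamma T=T$.
Otherwise let $T$ be a tile whose interior meets the axis.
In both cases $F_{\gamma T}=F_T$.
Thus $\gamma^\sigma=F_T\gamma F_T^{-1}$, and $\sigma$ fixes the traces.

Assume now that the axis crosses a $\sigma$-fold.
Choose $x$ on the axis so that such a crossing lies in the interior of $[x,\gamma x]$.
The image of this segment under $F$ is a path of the same length, which is not locally geodesic at the crossing.
Hence
\[
d(Fx,\gamma^\sigma Fx)<d(x,\gamma x),
\]
and $\gamma^\sigma$ has smaller translation length than $\gamma$.
The translation length is the logarithm of the spectral radius in the adjoint representation, so it is determined by the traces of all powers.
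Therefore $\sigma$ moves one of these traces.

(2) Let $\Lambda\subset\Gamma$ be subarithmetic and let $\sigma\in\Gal(K/k)$.
The map $F$ of Lemma~\ref{lem:folding} is injective on $C(\Lambda)$ by Proposition~\ref{prop:isometric}.
It is not injective near any point of a $\sigma$-fold.
Every wall with $a_H\neq1$ is a $\sigma$-fold for some $\sigma$, so the interior of $C(\Lambda)$ meets no such wall.
This interior is non-empty and connected.
Hence $C(\Lambda)$ lies in a unique block, which $\Lambda$ stabilizes.
\end{proof}

\section{Examples and applications}\label{sec:examples}

We now apply Theorem~\ref{th:intro-gluings} to a cycle of three pieces.

\begin{example}\label{ex:cycle}
Let $k$ be $\Q$ or $\Q(\sqrt2)$.
Let $f_0$ be a form over $k$ of signature $(n-1,1)$, whose conjugate is positive definite if $k\neq\Q$.
Let $a_1,a_2,a_3$ be distinct odd primes.
By \cite[\S4]{Mila}, which relies on \cite[Prop.~4.3]{GL}, there are arithmetic pieces $M_1,M_2,M_3$ for the forms $f_0+a_ix_n^2$, each with two boundary components.
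All these components are canonically identified with one quotient of $\Hy_{f_0}$.

Glue $M_i$ to $M_{i+1}$ for $i\in\Z/3$ using these identifications, and let $M=\Gamma\bs\Hy^n$ be the result.
It is compact if $k=\Q(\sqrt2)$, and non-compact if $k=\Q$.
We say that a tile has \emph{type} $i$ if it covers $M_i$.
A wall between tiles of types $i$ and $i+1$ has twisting class $a_ia_{i+1}$.
These three classes are distinct and non-trivial.
In particular the blocks are the tiles, and the type of a tile is determined by the twisting classes of its walls.
By \cite[Th.~4.1]{Mila}, the trace field of $M$ is $k(\sqrt{a_1a_2},\sqrt{a_1a_3})$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{th:intro-generation}]
Let $\Gamma$ be as in Example~\ref{ex:cycle}, and let $\mathcal C$ be its commensurator in $\PO(n,1)$.
We first show that $\mathcal C$ permutes the tiles and preserves their types.

Let $\delta\in\mathcal C$ and let $T$ be a tile.
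The group $\Lambda=\Gamma\cap\delta\Gamma_T\delta^{-1}$ has finite index in $\delta\Gamma_T\delta^{-1}$.
So it is subarithmetic, and $C(\Lambda)=\delta T$.
By the proof of Theorem~\ref{th:intro-gluings}(2), $\delta T$ lies in a tile $T'$.
Likewise $\delta^{-1}T'$ lies in a tile, which contains $T$ and hence equals $T$.
Thus $\delta T=T'$.
The $k$-structures $\delta V_T$ and $V_{T'}$ are both preserved up to scalars by $\Lambda$, so they are proportional.
It follows that $\delta$ preserves twisting classes, and therefore types.

Give a step between adjacent tiles the weight $1/3$ if the type increases by $1$ in $\Z/3$, and the weight $-1/3$ if it decreases.
For $\delta\in\mathcal C$ let $\phi(\delta)$ be the total weight of a path from a tile $T$ to $\delta T$.
The weights are $\mathcal C$-invariant and the adjacency graph is a tree.
So $\phi(\delta)$ depends neither on the path nor on $T$, and $\phi\colon\mathcal C\to\Z$ is a homomorphism vanishing on the stabilizers of tiles.
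A loop going once around $M$ shows that $\phi(\Gamma)=\Z$.

Now let $\Gamma'$ be a lattice commensurable with $\Gamma$.
Then $\Gamma'\subset\mathcal C$, and $\phi(\Gamma')$ is infinite cyclic.
If $\Lambda\subset\Gamma'$ is subarithmetic, then so is $\Lambda\cap\Gamma$.
The set $C(\Lambda)=C(\Lambda\cap\Gamma)$ therefore lies in a unique tile.
This tile is stabilized by $\Lambda$, so $\phi(\Lambda)=0$.

Varying the primes $a_i$ gives infinitely many trace fields, and hence infinitely many commensurability classes, for each of the two fields $k$.
\end{proof}

To a pseudo-arithmetic lattice $\Gamma$ of the first type over $K/k$, Emery and Mila attach finitely many \emph{subordinated} arithmetic lattices $\Gamma_i$ defined over $k$.
They ask in \cite[\S1.7]{EM} whether the groups $\Gamma\cap\Gamma_i$ generate $\Gamma$.
These intersections need not be Zariski-dense, but their adjoint traces lie in $k$.
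So the answer is negative in every dimension:

\begin{corollary}\label{cor:EM}
For each $n\geq4$ there is a compact gluing $\Gamma\bs\Hy^n$ of arithmetic pieces with trace field $k$ such that the subgroups of $\Gamma$ with adjoint traces in $k$ generate a subgroup of infinite index.
\end{corollary}
\begin{proof}
Take $k=\Q(\sqrt2)$ in Example~\ref{ex:cycle}.
Any element $\gamma\neq1$ of such a subgroup is loxodromic.
By Theorem~\ref{th:intro-gluings}(1), its axis crosses no wall.
Hence $\gamma$ stabilizes a tile, and $\phi(\gamma)=0$.
\end{proof}

\end{document}
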